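# On the order gap for harmonic maps into CAT(0) cube complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the order of a harmonic map into a CAT(0) cube complex of dimension $D$ is either $1$ or at least $1+\delta_D$, with $\delta_D>0$ independent of the complex and of the dimension of the domain. The best constant satisfies $2D\delta_D\to1$ as $D\to\infty$. At every point of order one, the rescalings converge to a unique tangent map with a logarithmic rate.

## 1. Introduction

This paper concerns the lowest possible orders of harmonic maps into cube complexes of nonpositive curvature.

Let $X$ be a locally finite CAT(0) cube complex, and let $u$ be a nonconstant energy minimizing map from a domain of $\mathbb R^n$, $n\ge2$, into $X$. The *order* of $u$ at $x_0$ is
$$\operatorname{ord}_u(x_0)=\lim_{r\to0}\frac{r\int_{B_r(x_0)}|\nabla u|^2}{\int_{\partial B_r(x_0)}d^2(u,u(x_0))}\ \ge 1 .$$
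A basic question in the regularity theory is whether the value $1$ is isolated among all orders, and how far away the next order lies.

Gromov and Schoen [GS] proved that there is such a gap when the target is a Euclidean building. Their result was extended by Daskalopoulos and Mese [DM] to complexes in which adjacent cells lie in a common totally geodesic manifold, and by Breiner, Dees and Mese [BDM] to buildings that are not locally finite. These gaps are not quantitative, and the proofs use the abundance of flats in the target. Cube complexes need not have this property: five squares around a vertex contain no Euclidean disc centered at that vertex.

Much more is known for trees, where the problem is that of *segregated densities* [CL, TT]. Here Soave and Terracini [ST] showed that the next order is $3/2$ in every dimension. A general cube complex leads to densities of which only some pairs are segregated, according to an arbitrary graph. The case of mutually competing groups was treated by Soave, Tavares, Terracini and Zilio [STTZ]. We are not aware of a published gap theorem for general cube complexes.

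Define
$$\delta_D:=\inf\{\operatorname{ord}_u(x_0)-1:\ \operatorname{ord}_u(x_0)>1\},$$
where the infimum runs over all $n$, all $X$ of dimension at most $D$, and all $u$ and $x_0$. Thus $\delta_1=1/2$. We prove:

**Theorem 1.1.** *For every $D\geq1$ we have $0<\delta_D\le\frac1{2D}$, and*
$$\lim_{D\to\infty}2D\,\delta_D=1 .$$

In particular $\delta_D\ge c/D$ for an absolute constant $c>0$. Since the order is upper semicontinuous, the points of order one form an open set. We do not know whether $\delta_D=\frac1{2D}$ for each $D\ge2$.

The proof rests on a dichotomy for the graph formed by the nonzero components of a tangent map. If this graph contains an odd cycle, the Friedland–Hayman inequality gives the explicit bound $1+\frac1{2D+1}$. Otherwise the graph is bipartite, the problem has a comparison principle, and we use moving planes. Gaussian estimates provide a starting plane, uniformly in $n$.

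Our second result describes the points of order one. Near $u(x_0)$ we identify $X$ with its tangent cone $\Sigma$, whose vertex we denote by $0$.

**Theorem 1.2.** *If $\operatorname{ord}_u(x_0)=1$, there is a nonzero $1$-homogeneous minimizer $P:\mathbb R^n\to\Sigma$ such that*
$$d\big(u(x_0+x),P(x)\big)\le C|x|\,\big|\log|x|\big|^{-c}\qquad\text{for all small }|x|,$$
*with $c>0$ depending only on $n$ and $\Sigma$.*

This follows from a logarithmic epiperimetric inequality, of the type introduced by Colombo, Spolaor and Velichkov [CSV]. For trees, an epiperimetric inequality at order one was proved by Ognibene and Velichkov [OV].

Section 2 describes the local model and the known results that we use. Section 3 treats odd cycles, including the example behind the upper bound. In Section 4 we study bipartite graphs and prove Theorem 1.1. Theorem 1.2 is proved in Section 5.

## 2. Some known results

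### 2.1. The local model

Let $G$ be a graph on $\{1,\dots,N\}$, and write $i\sim j$ for adjacent vertices. Its *orthant space* is
$$\Sigma=\Sigma_G:=\{y\in[0,\infty)^N:\ y_iy_j=0\text{ whenever }i\sim j\},$$
with the intrinsic distance $d$. We have $d(y,0)=|y|$. Passing through the componentwise minimum of $y$ and $y'$ shows that
$$|y-y'|\le d(y,y')\le\sqrt2\,|y-y'|.$$

By Gromov's link condition [BH, Chapter II.5], $\Sigma$ is a CAT(0) cube complex. Its dimension is the largest size of an independent set of $G$. A single edge gives $\Sigma=\mathbb R$, and disjoint unions of graphs give products.

Conversely, let $p\in X$ lie in an open $k$-cube. The link of this cube is a finite flag complex. Hence a neighborhood of $p$ is isometric to a neighborhood of $0$ in $\Sigma_G$, where $G$ consists of $k$ disjoint edges and the complement of the $1$-skeleton of the link. Moreover $\dim\Sigma_G\le\dim X$. It therefore suffices to study maps into orthant spaces.

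### 2.2. Minimizers

A curve in $\Sigma$ has the same length for $d$ as for the Euclidean distance. The energy of a map $u=(u_1,\dots,u_N)$ into $\Sigma$ is thus the usual Dirichlet energy. A *minimizer* is a map that minimizes it among $\Sigma$-valued maps with the same trace.

**Proposition 2.1** ([GS], [KS], [EF, Chapter 10]). *Let $u$ be a nonconstant minimizer in $B_1$.*

*a) $u$ is locally Lipschitz, and $\|\nabla u\|_{L^\infty(B_{1/2})}\le C\|\nabla u\|_{L^2(B_1)}$.*

*b) If $u(0)=0$, then $r\int_{B_r}|\nabla u|^2\big/\int_{\partial B_r}|u|^2$ is nondecreasing in $r$. Its limit $\lambda\ge1$ at $r=0$ is the degree of a nonzero homogeneous minimizer $\mathbb R^n\to\Sigma$.*

*c) If $\Psi:\Sigma\to\mathbb R$ is Lipschitz and convex along geodesics, then $\Psi(u)$ is subharmonic.*

A pair of minimizers $(u,v)$ is a minimizer into $\Sigma\times\Sigma$, so $d(u,v)$ is subharmonic. Taking difference quotients, we see that $|\partial_\tau u|^2$ is subharmonic for every direction $\tau$.

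Each $u_i$ is harmonic in $\Omega_i:=\{u_i>0\}$, and is therefore subharmonic. Multiplying $u_i$ by $1+t\varphi$, and deforming the domain by a vector field $Y$, we obtain
$$\int\nabla u_i\cdot\nabla(\varphi u_i)=0,\qquad \int|\nabla u|^2\operatorname{div}Y-2\sum_{k,l}(\partial_ku\cdot\partial_lu)\,\partial_kY^l=0. \tag{2.1}$$
Here $\varphi$ and $Y$ are Lipschitz and vanish on $\partial B_1$.

### 2.3. Homogeneous minimizers

Let $\gamma$ be the standard Gaussian probability measure on $\mathbb R^n$. On cones it agrees with the normalized measure of the sphere. We use the Friedland–Hayman inequality in the following form.

**Theorem 2.1** ([FH]). *Let $f\ge0$ be continuous, subharmonic, not identically zero, and homogeneous of degree $\lambda\in(0,\frac32)$. Then*
$$\gamma(\{f>0\})\ge1-\lambda/2 .$$

Let $u\not\equiv0$ be a homogeneous minimizer of degree $1+\delta$, with $0<\delta<1/3$. Delete from $G$ the vertices with $u_i\equiv0$, and keep one connected component of the remaining graph. The corresponding components of $u$ still form a minimizer, and the dimension of the target has not increased. We call such a minimizer *reduced*.

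Its graph has at least two vertices, since a minimizer into $[0,\infty)$ is harmonic and cannot vanish at $0$ unless it is zero. By Theorem 2.1, each connected component of each $\Omega_i$ has measure at least $(1-\delta)/2>1/3$. As every vertex has a neighbor, we conclude that
$$\Omega_i\text{ is connected},\qquad\gamma(\Omega_i)\ge\frac{1-\delta}2,\qquad\gamma\big(\mathbb R^n\setminus(\Omega_i\cup\Omega_j)\big)\le\delta\ \text{ if }i\sim j. \tag{2.2}$$
Taking $\varphi$ in (2.1) to be the Gaussian density, after a cutoff, we also get
$$\int|\nabla u_i|^2\,d\gamma=(1+\delta)\int u_i^2\,d\gamma. \tag{2.3}$$

## 3. Graphs with an odd cycle

In this section we show that odd cycles give both a lower and an upper bound for the order.

**Lemma 3.1.** *Let $u$ be a reduced minimizer of degree $1+\delta$, with $\dim\Sigma\le D$. If $G$ is not bipartite, then $\delta\ge\frac1{2D+1}$.*

*Proof.* Take a shortest odd cycle, of length $2k+1$. It has no chords, so it contains an independent set of size $k$. Hence $k\le D$. Every point belongs to at most $k$ of the sets $\Omega_i$ along the cycle. By (2.2),
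$$(2k+1)\frac{1-\delta}2\le k,$$
that is, $\delta\ge\frac1{2k+1}$. ∎

**Lemma 3.2.** *Let $G$ be the cycle of length $2D+1$, so that $\dim\Sigma=D$. For every $n\ge2$ there is a nonzero homogeneous minimizer $\mathbb R^n\to\Sigma$ of degree $\lambda=1+\frac1{2D}$.*

*Proof.* It suffices to take $n=2$, since adding dummy variables preserves minimality. In polar coordinates, set
$$u_k=r^\lambda\sin(\lambda\theta-k\pi)\quad\text{for }\ \frac{k\pi}\lambda\le\theta\le\frac{(k+1)\pi}\lambda,$$
and $u_k=0$ outside this sector. Since $(2D+1)\pi/\lambda=2\pi D$, the function $u_k$ depends only on $k$ modulo $2D+1$. Consecutive sectors have disjoint interiors, so $u$ takes values in $\Sigma$. The $2D+1$ boundary rays are distinct, because $D$ and $2D+1$ are coprime.

Away from these rays, $u$ is harmonic as a map into $\mathbb R^N$. Near a point $x\neq0$ on the ray between the sectors $k$ and $k+1$, the functions $u_k-u_{k+1}$ and $u_j$, $j\ne k,k+1$, are harmonic. Every $\Sigma$-valued map $v$ satisfies
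$$|\nabla v|^2=|\nabla(v_k-v_{k+1})|^2+\sum_{j\ne k,k+1}|\nabla v_j|^2 .$$
Hence $u$ is a minimizer near each point other than the origin.

Let $v$ be a minimizer in $B_1$ with the trace of $u$. Then $d(u,v)\in H^1_0(B_1)$ is continuous in $B_1$ and subharmonic in $B_1\setminus\{0\}$. It is therefore subharmonic in $B_1$, and $u=v$. ∎

## 4. Bipartite graphs

In this section $G$ is bipartite, with vertex classes $A$ and $B$. Our goal is the following counterpart of Lemma 3.1.

**Proposition 4.1.** *For each $m\in(0,\frac12)$ there is $\bar\delta(m)\in(0,\frac13)$, depending only on $m$, with the following property. If $u$ is a reduced minimizer of degree $1+\delta$, with $G$ bipartite, $\dim\Sigma\le D$ and $\delta\le\bar\delta(m)$, then*
$$D\delta\ge\tfrac12-m .$$

We order $\Sigma$ by declaring
$$y\succeq y'\quad\Longleftrightarrow\quad y_a\ge y_a'\ \text{ for all } a\in A,\quad y_b\le y'_b\ \text{ for all } b\in B .$$
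Let $\Psi(y,y')$ be the distance in $\Sigma\times\Sigma$ from $(y,y')$ to the closed cone $\mathcal O=\{y\succeq y'\}$.

**Lemma 4.1.** *If $u$ and $v$ are minimizers, then $\Psi(u,v)$ is subharmonic.*

*Proof.* Define $y\vee y'$ by taking the maximum in the coordinates of $A$ and the minimum in those of $B$. Define $y\wedge y'$ by the opposite choice. Both points lie in $\Sigma$.

Let $c,c':[0,1]\to\Sigma$ be constant speed geodesics with $c\succeq c'$ at both endpoints. The curves $c\vee c'$ and $c\wedge c'$ have the endpoints of $c$ and $c'$ respectively, and the sum of their energies equals that of $c$ and $c'$. Geodesics are the unique energy minimizers, so $c=c\vee c'$.

Thus $\mathcal O$ is convex. The distance to a closed convex subset of a CAT(0) space is convex, and Proposition 2.1 c) applies. ∎

For $e\in\mathbb S^{n-1}$, let $\sigma_e$ be the reflection across $e^\perp$. Set
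$$E_A=\bigcap_{a\in A}\Omega_a,\qquad E_B=\bigcap_{b\in B}\Omega_b,\qquad T_e=\{x:\ x\cdot e>0,\ x\in E_A,\ \sigma_ex\in E_B\}.$$
The next lemma says that no reflection can carry a sizable part of $E_A$ into $E_B$. Its proof uses moving planes and a rotation of the direction of monotonicity. For two competing densities, arguments of this kind appear in Farina–Soave [FS].

**Lemma 4.2.** *If $u$ is a reduced minimizer of degree $1+\delta$, then $\gamma(T_e)\le\delta/2$ for every $e$.*

*Proof.* Define
$$q_e(x)=\Psi(u(x),u(\sigma_ex))\quad\text{if }x\cdot e>0,$$
and $q_e=0$ elsewhere. This function is nonnegative, continuous and homogeneous of degree $1+\delta$. It is subharmonic by Lemma 4.1. Theorem 2.1 gives
$$\gamma(\{q_e>0\})<\frac{1-\delta}2\quad\Longrightarrow\quad q_e\equiv0. \tag{4.1}$$
Let $\mathcal P$ be the closed set of directions $e$ with $q_e\equiv0$.

*Step 1: If $e\in\mathcal P$, then $u(x+te)\succeq u(x)$ for all $x$ and all $t\ge0$.*

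For fixed $s\in\mathbb R$, the function
$$x\mapsto\Psi\big(u(x+se),u(\sigma_ex+se)\big)$$
is subharmonic in $\{x\cdot e>0\}$ and vanishes on the boundary. Since $q_e\equiv0$ and $|\nabla u|\le C|x|^\delta$, it is $O(|x|^\delta)$ at infinity. As $\delta<1$, it vanishes by the Phragmén–Lindelöf principle. Letting $s$ vary gives the claim.

*Step 2: Let $V_i=\{e\in\mathbb R^n:\partial_eu_i\equiv0\}$ and $\mathcal U=\mathbb S^{n-1}\setminus\bigcup_iV_i$. Then $\mathcal P\cap\mathcal U$ is open.*

Let $e\in\mathcal P\cap\mathcal U$. The sets $\Omega_i$ are connected, so Step 1 and the strong maximum principle give $\partial_eu_a>0$ in $\Omega_a$ and $\partial_eu_b<0$ in $\Omega_b$. Consequently
$$u_a(y)<u_a(\sigma_ey)\ \text{ if }y\in\Omega_a,\ y\cdot e<0,\qquad u_b(x)<u_b(\sigma_ex)\ \text{ if }x\in\Omega_b,\ x\cdot e>0. \tag{4.2}$$

If $q_{e'}(x)>0$, then $u_a(\sigma_{e'}x)>u_a(x)$ for some $a$, or $u_b(x)>u_b(\sigma_{e'}x)$ for some $b$. Substituting $y=\sigma_{e'}x$ in the first case, we find
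$$\begin{aligned}\gamma(\{q_{e'}>0\})\le{}&\sum_{a}\gamma\big(\{y\in\Omega_a:\ y\cdot e'<0,\ u_a(y)>u_a(\sigma_{e'}y)\}\big)\\&+\sum_b\gamma\big(\{x\in\Omega_b:\ x\cdot e'>0,\ u_b(x)>u_b(\sigma_{e'}x)\}\big).\end{aligned}$$
By (4.2) and dominated convergence, the right-hand side tends to $0$ as $e'\to e$. Hence $e'\in\mathcal P$ for $e'$ near $e$, by (4.1).

*Step 3: $\mathcal P\cap\mathcal U=\emptyset$.*

Each subspace $V_i$ has codimension at least two. Otherwise $u_i$ would depend on one variable and be affine where positive, which is impossible as $\delta>0$. Thus $\mathcal U$ is connected.

If some $e$ belonged to $\mathcal P\cap\mathcal U$, Step 2 would give $\mathcal U\subset\mathcal P$. Then $\pm e\in\mathcal P$, and $\partial_eu\equiv0$ by Step 1. This contradicts $e\in\mathcal U$.

*Step 4: Conclusion.*

Suppose $\gamma(T_e)>\delta/2$. Every vertex has a neighbor, so for $x\in T_e$ we have
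$$u_a(x)>0=u_a(\sigma_ex),\qquad u_b(x)=0<u_b(\sigma_ex)$$
for all $a$ and $b$. This shows that $e\in\mathcal U$ and that $q_e=0$ on $T_e$. By (4.1), $e\in\mathcal P$, contradicting Step 3. ∎

We outline the proof of Proposition 4.1. If $D\delta<\frac12-m$, the spaces between adjacent supports are too small to exhaust a half-space, and $E_A$ has measure at least $m$. Outside one small exceptional set, all the $\Omega_i$ are close to half-spaces. It follows that their oriented normals lie in a common hemisphere, and the pole of this hemisphere violates Lemma 4.2.

*Proof of Proposition 4.1.* Suppose that $D\delta<\frac12-m$. The sets $A$ and $B$ are independent, so
$$|A|,|B|\le D,\qquad N\le2D\le1/\delta .$$
Fix $\eta=m/64$. All constants in this proof depend only on $m$.

*Step 1: $\gamma(E_A)\ge m$.*

Take a spanning tree of $G$ with root $a_0\in A$. For $a\in A\setminus\{a_0\}$, let $b(a)\in B$ be its parent.

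Given $x\in\Omega_{a_0}\setminus E_A$, choose $a\in A$ closest to the root with $x\notin\Omega_a$. Then $x\in\Omega_{a'}$, where $a'$ is the parent of $b(a)$. Hence $x\notin\Omega_a\cup\Omega_{b(a)}$. By (2.2),
$$\gamma(E_A)\ge\frac{1-\delta}2-(D-1)\delta\ge m .$$

*Step 2: There are unit vectors $\xi_i$ and functions $\rho_i$ with*
$$\Omega_a=\{x\cdot\xi_a+\rho_a>0\},\qquad\Omega_b=\{x\cdot\xi_b+\rho_b<0\}, \tag{4.3}$$
*such that $Z:=\bigcup_i\{|\rho_i|\ge\eta\}$ satisfies $\gamma(Z)\le C/|\log\delta|$ for small $\delta$.*

Given $i$, pick $j\sim i$. Choose $s,t>0$ so that $F=su_i-tu_j$ has mean zero and norm one in $L^2(\gamma)$. Then $\Omega_i=\{F>0\}$, and $\int|\nabla F|^2d\gamma=1+\delta$ by (2.3).

Let $w_k$ be the squared norm of the component of degree $k$ in the Hermite expansion of $F$. We have $w_0=0$, $\sum w_k=1$ and $\sum kw_k=1+\delta$. Thus $\sum_{k\ge2}(k-1)w_k=\delta$, and
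$$F=x\cdot v+\rho,\qquad|v|^2\ge1-\delta,\qquad\int\rho^2d\gamma\le\delta,\qquad\int|\nabla\rho|^2d\gamma\le2\delta .$$
Dividing by $|v|$ if $i\in A$, and by $-|v|$ if $i\in B$, gives (4.3).

The function $\varphi=\min\{(2|\rho_i|/\eta-1)^+,1\}$ satisfies
$$\gamma(\{\varphi>0\})\le C\delta,\qquad\int|\nabla\varphi|^2d\gamma\le C\delta .$$
If $\varphi\not\equiv0$, Jensen's inequality and the logarithmic Sobolev inequality of Gross [G] give
$$\log\frac1{\gamma(\{\varphi>0\})}\int\varphi^2d\gamma\le\int\varphi^2\log\frac{\varphi^2}{\int\varphi^2d\gamma}\,d\gamma\le2\int|\nabla\varphi|^2d\gamma .$$
Hence $\gamma(\{|\rho_i|\ge\eta\})\le C\delta/|\log\delta|$. The claim follows by summing over the at most $1/\delta$ indices.

*Step 3: There are $e\in\mathbb S^{n-1}$ and $c_0>0$ with $\xi_i\cdot e\ge c_0$ for all $i$.*

A point of $E_A$ lies in every $\Omega_a$ and in no $\Omega_b$. By (4.3), the set
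$$K=\{x:\ x\cdot\xi_i\ge-\eta\text{ for all }i\}$$
contains $E_A\setminus Z$. So $\gamma(K)\ge m/2$ if $\delta$ is small.

Let $p=\sum p_i\xi_i$, with $p_i\ge0$ and $\sum p_i=1$, be the point of the convex hull of the $\xi_i$ nearest to the origin. On $K$ we have
$$\sum p_i|x\cdot\xi_i|\le2\eta+x\cdot p .$$
Put $R=\sqrt{8/m}$ and $s=2\eta+R|p|$. By Chebyshev's inequality, $\gamma(\{|x\cdot p|>R|p|\})\le m/8$.

If $\sum p_i|x\cdot\xi_i|\le s$, then the indices with $|x\cdot\xi_i|\le2s$ have total weight at least $\frac12$. Each strip $\{|x\cdot\xi_i|\le2s\}$ has measure at most $2s$, so this happens on a set of measure at most $4s$. Therefore
$$\frac m2\le\gamma(K)\le\frac m8+8\eta+4R|p|,$$
which gives $|p|\ge c_0:=m/(16R)$. By the choice of $p$, the vector $e=p/|p|$ satisfies $\xi_i\cdot e\ge|p|$ for all $i$.

*Step 4: $\gamma(T_e)>\delta/2$ if $\delta$ is small.*

The function $h(x)=\max_i(-x\cdot\xi_i)$ is $1$-Lipschitz, so its variance is at most $1$ by the Gaussian Poincaré inequality. Since $h\le\eta$ on $K$, its mean is at most $\eta+\sqrt{2/m}$.

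Let $R_1=\eta+\sqrt{2/m}+3$. Chebyshev's inequality, applied to $h(x)$ and $h(-x)$, yields
$$\gamma\big(\{\max_i|x\cdot\xi_i|\le R_1\}\big)\ge\tfrac79 .$$
Write $x=x'+te$ with $x'\perp e$. Since $\gamma(\{|t|>2\})\le\frac14$, the condition $\max_i|x'\cdot\xi_i|\le R_1+2$ holds on a set of measure at least $\frac12$. By the independence of $x'$ and $t$, the set
$$T=\big\{\max_i|x'\cdot\xi_i|\le R_1+2,\quad t>(R_1+3)/c_0\big\}$$
has measure at least some $c_1>0$.

On $T$ we have $x\cdot\xi_i>1$ and $\sigma_ex\cdot\xi_i<-1$ for all $i$. By (4.3), $T\setminus(Z\cup\sigma_eZ)\subset T_e$. Thus
$$\gamma(T_e)\ge c_1-\frac C{|\log\delta|}>\frac\delta2$$
for $\delta\le\bar\delta(m)$. This contradicts Lemma 4.2. ∎

*Proof of Theorem 1.1.* The upper bound is Lemma 3.2. For the lower bound fix $m\in(0,\frac12)$. We may assume that $\bar\delta(m)\le m$.

Suppose that $1+\delta$ is an order, with $0<\delta\le\bar\delta(m)$. By Section 2, it is the degree of a reduced minimizer with $\dim\Sigma\le D$. Either Lemma 3.1 or Proposition 4.1 applies, and both give $D\delta\ge\frac12-m$. Consequently
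$$\delta_D\ge\min\Big\{\bar\delta(m),\ \frac{1-2m}{2D}\Big\}>0 .$$
Letting $D\to\infty$ and then $m\to0$ completes the proof. ∎

## 5. Points of order one

In this section $G$ is arbitrary, and constants depend on $n$ and $N$. Write $S=\partial B_1$, and set
$$E(v)=\int_{B_1}|\nabla v|^2,\qquad W(v)=E(v)-\int_S|v|^2,\qquad Q(f)=\int_S|\nabla_Sf|^2-(n-1)f^2 .$$
We identify functions on $S$ with their $1$-homogeneous extensions, so that $W(f)=Q(f)/n$. We say that $z\in H^1(B_1;\Sigma)$ is *$\varepsilon$-minimal* if $E(z)\le E(v)+\varepsilon^2$ for every $\Sigma$-valued $v$ with the same trace.

**Proposition 5.1** (Logarithmic epiperimetric inequality). *Let $z$ be $1$-homogeneous and $\varepsilon$-minimal, with $\|z\|_{L^2(S)}\le1$ and $0<\varepsilon<1$. Then*
$$W(z)\le C\varepsilon^{1+\kappa},\qquad\kappa=4^{-N-1}.$$

The idea is to discard the small components, and to show that each remaining connected group depends almost on one variable. We begin with the estimate for such a group.

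**Lemma 5.1.** *Let $z$ be $1$-homogeneous and $\beta$-minimal. Write $x=(x',x_n)$ and $\vartheta=\|\nabla_{x'}z\|_{L^2(B_1)}$. Then*
$$W(z)\le C(\vartheta\beta+\beta^2).$$

The vector field used below is of the kind employed by Simon [Si] for cylindrical cones. In Step 3 we test a Laplacian of fixed sign against a function and its perturbations of both signs, as Savin and Yu [SY] do in the thin obstacle problem.

*Proof.* Let $v$ be a minimizer with the trace of $z$, so that $W(z)\le W(v)+\beta^2$. Put $g^v_{kl}=\partial_kv\cdot\partial_lv$, and define $g^z$ similarly.

*Step 1: We have*
$$W(v)\le(n+2)\int_{B_1}\sum_{k,l<n}K_{kl}\,g^v_{kl},\qquad K_{kl}=(x_n^2+|x|^2-1)\delta_{kl}+x_kx_l. \tag{5.1}$$

Let $\zeta=(1-|x|^2)/2$ and $R=x\cdot\nabla v$. We use (2.1) with $\varphi=\zeta$, with $Y=\zeta x$, and with $Y=\zeta x_ne_n$. This gives the following identities on $B_1$:
$$\int\zeta|\nabla v|^2=\int v\cdot R,\qquad E(v)=n\int\zeta|\nabla v|^2+2\int|R|^2,$$
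$$\int|R|^2-\zeta|\nabla v|^2=\int(x_n^2-2\zeta)|\nabla_{x'}v|^2+|x'\cdot\nabla_{x'}v|^2 .$$
By the first and third, the integral in (5.1) equals $\int R\cdot(R-v)$. The first two, together with $\int_S|v|^2=\int(n|v|^2+2v\cdot R)$, give
$$W(v)=(n+2)\int R\cdot(R-v)-n\int|R-v|^2 .$$
This proves (5.1).

*Step 2: For each unit vector $\tau\perp e_n$,*
$$\int_{B_1}\big||\partial_\tau v|^2-|\partial_\tau z|^2\big|\le C(\vartheta\beta+\beta^2). \tag{5.2}$$

Let $w(x)$ be the midpoint of $v(x)$ and $z(x)$ in $\Sigma$. By convexity of $d$, we have $|\partial_\nu w|\le\frac12(|\partial_\nu v|+|\partial_\nu z|)$ for every direction $\nu$. Summing the squares over an orthonormal basis containing $\tau$, we get
$$E(v)\le E(w)\le\tfrac12E(v)+\tfrac12E(z)-\tfrac14\int_{B_1}(|\partial_\tau v|-|\partial_\tau z|)^2 .$$
The last integral is thus at most $2\beta^2$, and (5.2) follows from the Cauchy–Schwarz inequality.

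*Step 3: For each such $\tau$ and each spherical harmonic $H$ of degree two,*
$$\Big|\int_SH\,|\partial_\tau z|^2\Big|\le C\|H\|_{L^\infty}(\vartheta\beta+\beta^2). \tag{5.3}$$

Fix a nonzero $\chi\in C_c^\infty(0,1)$ with $\chi\geq0$, and let
$$\psi_\pm=\chi(|x|)\big(\|H\|_{L^\infty}\pm H(x/|x|)\big)\ge0 .$$
Since $|\partial_\tau v|^2$ is subharmonic, $\int|\partial_\tau v|^2\Delta\psi_\pm\ge0$. Since $|\partial_\tau z|^2$ is $0$-homogeneous,
$$\int_{B_1}|\partial_\tau z|^2\Delta\psi_\pm=\mp2n\int_0^1\chi(r)\,r^{n-3}dr\int_SH\,|\partial_\tau z|^2 .$$
Now (5.2), used with both signs, gives (5.3).

To conclude, note that by polarization (5.2) and (5.3) hold for all entries $g_{kl}$ with $k,l<n$. By (5.2) we may replace $g^v$ with $g^z$ in (5.1). The kernel $K_{kl}$ is the sum of a homogeneous harmonic quadratic polynomial and the radial function $(\frac{n+2}n|x|^2-1)\delta_{kl}$. The first part is controlled by (5.3). The second has mean zero in $B_1$, so it integrates to zero against the $0$-homogeneous function $g^z_{kl}$. ∎

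Next we record an elementary case of stability in the Friedland–Hayman inequality. See [AKN] for much finer results.

**Lemma 5.2.** *Let $f,h\in H^1(S)$ be nonnegative with unit $L^2$ norms. Suppose that $fh=0$ and $Q(f),Q(h)\le\sigma$, where $\sigma\geq0$. Then there is $\nu\in S$ such that*
$$\|f-c_n(x\cdot\nu)^+\|_{L^2(S)}+\|h-c_n(x\cdot\nu)^-\|_{L^2(S)}\le C\sqrt\sigma,$$
*where $c_n=\|x_1^+\|_{L^2(S)}^{-1}$. Moreover $\int_{B_1}|\partial_\tau f|^2+|\partial_\tau h|^2\le C\sigma$ for all unit vectors $\tau\perp\nu$.*

*Proof.* We may assume that $\sigma$ is small. After exchanging $f$ and $h$ if necessary, $F=f-th$ has mean zero for some $t\in(0,1]$. Since $Q(F)\le2\sigma$, an expansion in spherical harmonics gives $\|F-\ell\|_{H^1(S)}\le C\sqrt\sigma$ for a linear function $\ell$.

We have $f=F^+$ and $th=F^-$, while $\ell^+$ and $\ell^-$ have equal norms. Hence $t=1+O(\sqrt\sigma)$ and $\ell=(c_n+O(\sqrt\sigma))\,x\cdot\nu$, which gives the first estimate. The second follows from $|\partial_\tau f|^2+t^2|\partial_\tau h|^2=|\partial_\tau(F-\ell)|^2$. ∎

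*Proof of Proposition 5.1.* Let $a_i=\|z_i\|_{L^2(S)}$.

*Step 1: $Q(z_i)\le C\varepsilon(a_i+\varepsilon)$.*

We may assume $a_i>0$. Replacing $z_i$ by $|x|^tz_i$, with $t>0$, gives a competitor. Therefore
$$\frac{Q(z_i)}n-\frac{Q(z_i)+t^2a_i^2}{n+2t}\le\varepsilon^2 .$$
Choose $t=\varepsilon/a_i$.

*Step 2: Removal of the small components.*

The $N+1$ intervals $(\varepsilon^{1-\eta/4},\varepsilon^{1-\eta}]$, with $\eta=1,4^{-1},\dots,4^{-N}$, are disjoint. Fix $\eta$ whose interval contains no $a_i$, and put $\beta=\varepsilon^{1-\eta/4}\geq\varepsilon$. Call $i$ *small* if $a_i\le\beta$, and *large* if $a_i>\varepsilon^{1-\eta}$. By Step 1,
$$\|z_i\|_{H^1(S)}\le C\beta\ \text{ for small }i,\qquad Q(z_i/a_i)\le C\varepsilon^\eta\ \text{ for large }i. \tag{5.4}$$

Let $J$ be a connected component of the graph induced on the large vertices, and let $z_J=(z_i)_{i\in J}$. We claim that $z_J$ is $C\beta$-minimal for the graph induced on $J$.

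Indeed, let $v_J$ be a minimizer with the trace of $z_J$. Multiply all small components of $z$ by $(2|x|-1)^+$, and replace $z_J$ in $B_{1/2}$ by $\frac12v_J(2x)$. The resulting map is a competitor for $z$. Hence
$$2^{-n}\big(E(z_J)-E(v_J)\big)\le\varepsilon^2+C\beta^2,$$
as claimed.

*Step 3: $W(z_J)\le C(\varepsilon^{\eta/2}\beta+\beta^2)$ for each $J$.*

If $J$ has at least two vertices, apply Lemma 5.2 on each of its edges, with $\sigma=C\varepsilon^\eta$. Two edges with a common vertex give directions $\nu$ that agree, up to sign, within $C\varepsilon^{\eta/2}$. Since $J$ is connected, after a rotation we have $\|\nabla_{x'}z_J\|_{L^2(B_1)}\le C\varepsilon^{\eta/2}$. Lemma 5.1 gives the claim.

If $J$ is a single vertex, then $v_J$ is harmonic. Let $w_k$ be the squared norm of the spherical harmonic component of degree $k$ of its trace. Then
$$W(z_J)=\frac1n\sum_k(k-1)(k+n-1)w_k\le\frac{n+1}n\sum_k(k-1)^2w_k=(n+1)\big(E(z_J)-E(v_J)\big),$$
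which is at most $C\beta^2$.

Summing over all $J$, and using (5.4) for the small components, we obtain
$$W(z)\le C(\varepsilon^{1+\eta/4}+\varepsilon^{2-\eta/2})\le C\varepsilon^{1+\kappa}.\qquad∎$$

*Proof of Theorem 1.2.* After translating and rescaling, we may assume that $u$ is a minimizer in $B_1$, with $x_0=0$, $u(0)=0$ and $|\nabla u|\le c_*$. Here $c_*$ is a small dimensional constant. Set
$$u_r(x)=\frac{u(rx)}r,\qquad\omega(r)=W(u_r),\qquad\Gamma(r)=\|x\cdot\nabla u_r-u_r\|_{L^2(S)},$$
and let $z_r$ be the $1$-homogeneous extension of the trace of $u_r$. By Proposition 2.1 b), $\omega\ge0$.

For almost every $r$, the identities (2.1) give
$$E(u_r)=\int_Su_r\cdot\partial_\nu u_r,\qquad(n-2)E(u_r)=\int_S|\nabla_Su_r|^2-|\partial_\nu u_r|^2 ,$$
where $\nu$ is the outer normal. These yield the usual Weiss identities
$$r\omega'(r)=2\Gamma(r)^2,\qquad W(z_r)-\omega(r)=\frac1n\Gamma(r)^2 .$$
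Thus $z_r$ is $\Gamma(r)$-minimal, and Proposition 5.1 gives $\omega\le W(z_r)\le C\Gamma^{1+\kappa}$. Where $\omega>0$, it follows that
$$r\omega'\ge c\,\omega^{\frac2{1+\kappa}},\qquad\frac\Gamma r\le C\,\omega^{-\frac1{1+\kappa}}\,\omega' .$$
Where $\omega=0$, we have $\Gamma=0$ almost everywhere. Integrating, we find for $0<s<r\le1$ that
$$\|u_r-u_s\|_{L^2(S)}\le\int_s^r\Gamma(t)\frac{dt}t\le C\omega(r)^{\frac\kappa{1+\kappa}}\le C(1+|\log r|)^{-\kappa}. \tag{5.5}$$

The traces of $u_r$ therefore converge. Let $P$ be the $1$-homogeneous extension of their limit. Interpolating (5.5) with the Lipschitz bound gives the pointwise estimate in the theorem.

The map $P$ is a minimizer. Indeed, if $v$ is a minimizer with its trace, then $d(u_r,v)\le\sup_Sd(u_r,P)\to0$ by the maximum principle.

It remains to show that $P\not\equiv0$. Since the order is one, the maps $\tilde u_r=u_r/\|u_r\|_{L^2(S)}$ satisfy $W(\tilde u_r)\to0$ as $r\to0$. They are uniformly Lipschitz in $B_1$, by Proposition 2.1 and the doubling property that follows from part b). Applying (5.5) to a fixed multiple of $\tilde u_r$, we see that its blow-up lies within $o(1)$ of $\tilde u_r$ in $L^2(S)$. This blow-up is thus nonzero for small $r$, and it is a multiple of $P$. ∎
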